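\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F_2}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\bc}{\mathbf c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sig}{sig}
\DeclareMathOperator{\rad}{rad}

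\begin{document}
\title{Higher Selmer groups and the Hasse principle in Frobenian twist families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a principally polarised abelian variety over a number field. We consider the quadratic twists of $A$ whose ramified primes lie in a Chebotarev set. We determine the distribution of their $2^\infty$-Selmer groups, jointly with the position of the Selmer classes common to the whole family. We assume one condition on $A[4]$, and show that it is necessary. As a consequence we find the exact proportion of everywhere locally soluble twists of a $2$-covering that have no Brauer--Manin obstruction.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Selmer group distribution}
Let $A$ be a principally polarised abelian variety over a number field $F$, and put $V=A[2]$ and $G=\Gal(\bar F/F)$. For many $A$, Smith \cite{S1,S2} has found the distribution of the $2^\infty$-Selmer groups of the quadratic twists $A^\chi$. He assumes that no non-zero class is a Selmer element throughout the family. The families that arise from the Hasse principle are sparse, and are defined by the presence of such a class. For these, Bartel and Morgan \cite[Theorem 1.1]{BM} found the distribution of the $2$-Selmer rank when $F=\Q$ and $G$ acts trivially on $V$; the sequel \cite{BM2} allows extra endomorphisms. They propose extending their work to number fields, to other modules $V$, and to higher descents. We carry out all three extensions, and determine exactly when the resulting law holds.

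Let $L/F$ be a finite Galois extension containing $F(A[4])$. Let $C\subset\Gal(L/F)$ be a union of conjugacy classes with $1\in C$, and put $\delta=\#C/[L:F]$. Let $\Sigma$ be a finite set of places containing those above $2$ and $\infty$, those of bad reduction, and those ramified in $L$. We take $\Sigma$ large enough that the $\Sigma$-class number of $F$ is odd. Let $\cP$ be the set of primes outside $\Sigma$ with Frobenius in $C$.

For a quadratic character $\chi$, write $p\mid\chi$ if $p\notin\Sigma$ and $\chi$ is ramified at $p$, and put $\|\chi\|=\prod_{p\mid\chi}\Nm p$. Given local quadratic characters $(b_v)_{v\in\Sigma}$, set
\[
\cF=\{\chi:\ \chi|_{G_v}=b_v\text{ for all }v\in\Sigma,\text{ and }p\in\cP\text{ for all }p\mid\chi\}.
\]
We assume $\cF\ne\emptyset$ and order it by $\|\chi\|$. Extending a definition in \cite{BM}, let the \emph{systematic subspace} $S\subset H^1(F,V)$ consist of the classes that are unramified outside $\Sigma$, are trivial at all $p\in\cP$, and satisfy the Selmer condition of $A^{b_v}$ at all $v\in\Sigma$. It lies in $\Sel_2(A^\chi)$ for all $\chi\in\cF$. Put
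\[
j(\chi)=\dim\Sel_2(A^\chi)-\dim V^G-\dim S,\qquad V_k(\chi)=2^{k-1}\big(\Sel_{2^\infty}(A^\chi)[2^k]\big).
\]
If $\|\chi\|>1$, then $S$ embeds in $V_1$ with codimension $j$. The numbers $\dim V_k$ determine the group $\Sel_{2^\infty}(A^\chi)$, and $S\cap V_k$ consists of the systematic classes that survive a $2^k$-descent.

The \emph{type} of $\chi$ is the parity of $j(\chi)$ together with the restriction to $S$ of the Cassels--Tate pairing of $A^\chi$. We write $S^0$ for the radical of this restriction. The type depends only on the Frobenius classes of the primes $p\mid\chi$ in a fixed field, and the types that occur all have the same density (Proposition \ref{count}).

To a type we attach the following \emph{model}. Choose $j\ge0$ of the given parity with probability
\[
\alpha(j)=\prod_{i\ge1}(1+2^{-i})^{-1}\prod_{i=1}^j\frac2{2^i-1},
\]
and put $V_1=S\oplus\F^j$. Let $V_2$ be the radical of an alternating form on $S^0\oplus\F^j$, chosen uniformly among those vanishing on $S^0\times S^0$. For $k\ge2$, let $V_{k+1}$ be the radical of a uniformly random alternating form on $V_k$.

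For a $G$-submodule $U\subset V^m$ and $\sigma\in\Gal(L/F)$, put
\[
t_\sigma(U)=\dim\,(A^m/U)[2]^\sigma-\dim\,(V^m)^\sigma,\qquad t(U)=\frac1{\#C}\sum_{\sigma\in C}t_\sigma(U).
\]

\begin{condition}\label{cond}
For every $m\ge1$, every $G$-submodule $U\subset V^m$ either equals $V\otimes M$ for a subspace $M\subset\F^m$, or satisfies $t(U)<0$.
\end{condition}

\begin{theorem}\label{main}
\begin{enumerate}
\item Suppose that Condition \ref{cond} holds. As $\chi$ runs over the elements of $\cF$ of any type that occurs, the law of the sequence $(\dim V_k(\chi),\,S\cap V_k(\chi))_{k\ge1}$ converges in total variation to its law in the model. In particular $j(\chi)$ has law $\alpha$, and $100\%$ of the twists have $2^\infty$-Selmer corank at most $1$.
\item Suppose that Condition \ref{cond} fails. Then for some type that occurs, the law of $j(\chi)$ does not converge to its law in the model.
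\end{enumerate}
\end{theorem}

If $V$ is absolutely irreducible, then every submodule of $V^m$ is some $V\otimes M$, so the condition holds for every $C$. If $V$ is trivial, then $\sigma$ acts on $A[4]$ by $y\mapsto y+\gamma(\sigma)2y$ for an endomorphism $\gamma(\sigma)$ of $V$, and $-t_\sigma(U)$ is the rank of $\gamma(\sigma)\colon U\to V^m/U$. By \cite[Lemma 5.21]{BM}, the hypotheses of \cite[Theorem 1.1]{BM} therefore imply Condition \ref{cond}. That theorem is the assertion about $j(\chi)$ in this special case.

We do not assume that the Cassels--Tate pairing is alternating. On the other hand, unlike Smith, we give no error term. Nor do we determine the distribution when Condition \ref{cond} fails; for some such cases see \cite{S2,S3,PT,BM2}.

\subsection{Hasse principle for $2$-coverings and Kummer varieties}
For $\zeta\in H^1(F,V)$, let $Y_\zeta^\chi$ be the corresponding $2$-covering of $A^\chi$. Call it \emph{unobstructed} if its Brauer--Manin set is non-empty. If the $2$-primary Shafarevich--Tate group of $A^\chi$ is finite, this is equivalent to $Y^\chi_\zeta(F)\ne\emptyset$.

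\begin{theorem}\label{hasse}
Assume Condition \ref{cond}, and let $0\ne\zeta\in S$. Among the $\chi\in\cF$ of a given type, the proportion for which $Y_\zeta^\chi$ is unobstructed is $1/\#S^0$ if $\zeta\in S^0$ and $j+\dim S^0$ is odd. Otherwise it is $0$.
\end{theorem}

Here $j+\dim S^0$ has the parity of the $2^\infty$-Selmer corank. The theorem is an analogue of Stevenhagen's conjecture on the negative Pell equation, proved by Koymans and Pagano \cite{KP}.

Now start from any $\zeta\ne0$. Let $L$ split the $V$-torsor defined by $\zeta$, and let $C$ be the set of elements having a fixed point on that torsor.

\begin{corollary}\label{kummer}
If Condition \ref{cond} holds for this $C$, then
\[
\#\{\chi:\|\chi\|\le H,\ Y_\zeta^\chi\text{ is unobstructed}\}=(c+o(1))H(\log H)^{\delta-1}.
\]
We have $c>0$ if and only if, for some $(b_v)$, a type occurs with $\zeta\in S^0$ and $j+\dim S^0$ odd.
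\end{corollary}

In the cases treated by \cite[Theorem 1.3]{BM}, that theorem gives the order of magnitude of this count. Granting finiteness of Shafarevich--Tate groups, the corollary counts the twists that contribute rational points to the Kummer variety of $\zeta$. For the existence of such points when $V$ is absolutely irreducible, see \cite{M2} and its references.

\subsection{Hasse principle for genus $1$ curves}
In \cite[Corollary 1.2]{BM}, a proportion of soluble twists is bounded below by $0.4194$. The following result includes that setting and gives the true value.

\begin{corollary}\label{quartic}
Let $f\in F[x]$ be a separable quartic with no root in $F$. Let $A$ be the Jacobian of $y^2=f(x)$, and let $\zeta$ be the class of this curve. Suppose that Condition \ref{cond} holds, that $S=\{0,\zeta\}$, and that the twists in $\cF$ have odd $2^\infty$-Selmer corank. Then exactly half of the curves $dy^2=f(x)$ in the family are unobstructed. If the twists of corank $1$ have finite $2$-primary Shafarevich--Tate group, then exactly half have a rational point.
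\end{corollary}

For $F=\Q$, the finiteness needed here is announced in \cite{OAI}. We do not use that work.

\subsection{Strategy of proof of Theorem \ref{main}}
Like Smith \cite{S1,S2}, we cut the family into products of sets of primes, and express the sum of a Cassels--Tate pairing over a cube of twists by Frobenius elements. Smith controls a pairing through the ramification of its arguments, and systematic classes are unramified at the primes that vary. We instead regard a systematic class as an affine action of $G$, and record a fixed point at each such prime. This gives a pairing that is defined before the Selmer conditions at these primes are imposed (Section \ref{sec:prelim}).

In Section \ref{sec:cancel} we prove one cancellation theorem for this pairing, valid at every level of descent. We compare twists by writing cocycles on a free group, using a presentation in the style of Koch \cite{Ko}. We replace Smith's combinatorial argument by Gowers's form of the Cauchy--Schwarz inequality \cite{Go}; see \cite[Appendix A]{Cub} for a related use of it.

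Section \ref{sec:moments} computes moments of Selmer groups twisted by pairings with $S$, and proves part (2). There we use the linked indices of \cite{HB,FK}, Kane's character sum \cite{Ka}, the Tamagawa ratios of \cite{S2}, and the counting of injections by maximal isotropic subspaces from \cite{BM}. Section \ref{sec:higher} proves part (1). The point there is to treat simultaneously pieces of three consecutive pairings, which together form a single pairing on $S^\perp/S^0$.

\subsection{Notation}
We write $N=A[2^\infty]$ and $N^\chi=A^\chi[2^\infty]$. The Weil pairing $e$ on $V$, the local Tate pairings $\langle\,,\rangle_v$ and the local invariants take values in $\F$. Quadratic characters are written additively or as signs, as convenient. We let $G_v$ be a decomposition group, and $G_T$ the Galois group of the maximal extension unramified outside $T$. For $p\notin\Sigma$ we choose a Frobenius $\sigma_p\in G_p$ and a generator $\tau_p$ of tame inertia. A $1$-cocycle $c$ defines the \emph{affine action} $g\cdot y=gy+c(g)$. Pairings of $m$-tuples are summed over the coordinates. For the duality theorems that we use, see \cite[Chapters VII, VIII]{NSW}.

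\section{Preliminaries on Selmer groups}\label{sec:prelim}
By Chebotarev's theorem, every class in $S$ is inflated from $\Gal(L/F)$ and is trivial on $\langle\sigma\rangle$ for $\sigma\in C$. Hence enlarging $\Sigma$ splits $\cF$ into finitely many families with the same $S$, on each of which $\|\chi\|$ changes by a constant factor.

\subsection{Selmer conditions}
Let $p\mid\chi$, so that $\tau_p$ acts on $N^\chi$ as $-1$. If $c\in Z^1(G_p,N^\chi)$ and $2\hat z=c(\tau_p)$, then $c+d\hat z$ is unramified and takes values in $V$. The map
\[
n_p(c)=(c+d\hat z)(\sigma_p)
\]
identifies $H^1(F_p,N^\chi)$ with $V/(\sigma_p-1)V$, and the Selmer condition is $n_p(c)=0$. The Kummer image in $H^1(F_p,V)$ is $\partial_p(V^{\sigma_p})$, where the connecting map satisfies $(\partial_pz)(\tau_p)=z$. It is complementary to the unramified subgroup, both are isotropic, and
\begin{equation}\label{tate}
\langle c,\partial_pz'\rangle_p=e(n_p(c),z')\qquad\text{for }c\in H^1(F_p,V).
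\end{equation}

Let $R_\chi$ be the group of cocycles $G\to N^\chi$ satisfying the Selmer conditions at all places except the $p\mid\chi$. Let $\cU_\chi$ be the analogous subgroup of $H^1(F,V)$. Let $\cU^0_\chi\subset\cU_\chi$ consist of the classes trivial at all $p\mid\chi$. By Poitou--Tate duality, $\cU_\chi/\cU_\chi^0$ is its own orthogonal complement in $\bigoplus_{p\mid\chi}H^1(F_p,V)$. Thus
\begin{equation}\label{dimU}
\dim\cU_\chi=\dim\cU^0_\chi+\sum_{p\mid\chi}\dim V^{\sigma_p}.
\end{equation}

\begin{lemma}\label{alt}
The form $(c,c')\mapsto\sum_{p\mid\chi}e(n_p(c),c'(\tau_p))$ on $\cU_\chi$ is alternating. The parity of $j(\chi)+\sum_{p\mid\chi}\dim V^{\sigma_p}$ is constant on $\cF$.
\end{lemma}
\begin{proof}
There are quadratic forms $Q_v\colon H^1(F_v,V)\to\Q/\Z$ that refine the Tate pairings, vanish on Kummer images, and sum to zero on global classes \cite[\S4]{PR}. They are invariant under twisting \cite[Lemma 10.6]{M1}. For $p\mid\chi$, the form $Q_p$ therefore vanishes on both the Kummer image and the unramified subgroup, so $Q_p(c)=e(n_p(c),c(\tau_p))$. Summing over all places proves the first claim.

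Let $\cU^{\rm ur}\subset\cU_\chi$ consist of the classes unramified outside $\Sigma$; it is independent of $\chi$. A class $c$ is in the radical exactly when the tuple of unramified classes $(n_p(c))_p$ comes from $\cU_\chi$. So the radical is $\Sel_2(A^\chi)+\cU^{\rm ur}$. These two summands meet in $\cU^0_\chi$, and the second claim follows from \eqref{dimU}.
\end{proof}

\subsection{An extension of the Cassels--Tate pairing}
The Cassels--Tate pairing $\CT$ on $\Sel=\Sel_{2^\infty}(A^\chi)$ is antisymmetric, and its kernel is the maximal divisible subgroup. By \cite{PS} there is a class $\mathfrak c\in H^1(F,V)$ with $\CT(y,y)=\CT(y,\mathfrak c)$. This class is independent of $\chi$, is Selmer for every $\chi$, is inflated from $\Gal(F(V)/F)$, and is trivial on cyclic subgroups \cite[\S\S2.2--2.3]{M2}. So $\mathfrak c\in S$, and $\CT$ is alternating on $S^\perp\subset\Sel$.

Let $P\subset\cP$ be a finite set containing all $p\mid\chi$. A \emph{label} is a pair $w'=(\zeta',(z'_p)_{p\in P})$, where $\zeta'\in Z^1(G,V)$ represents an element of $S$, and $z'_p\in V$ is fixed by $G_p$ under the affine action of $\zeta'$. The labels $(dt,(t)_p)$ with $t\in V$ are called \emph{trivial}.

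Let $c\in R_\chi$. Choose a cochain $\tilde c$ on $G_{\Sigma\cup P}$ with $2\tilde c=c$. For $v\in\Sigma$, choose a local cocycle $\tilde c_v$ that satisfies the Selmer condition and $2\tilde c_v=c$. Then $\kappa=d\tilde c$ and $\xi_v=\tilde c-\tilde c_v$ take values in $V$, and $d\xi_v=\kappa$. Since $H^3(G_{\Sigma\cup P},\F)$ is detected at the real places, $\kappa\cup\zeta'=d\eta$ for some cochain $\eta$. Define
\begin{equation}\label{pair}
[c,w']=\sum_{v\in\Sigma}\inv_v(\xi_v\cup\zeta'+\eta)+\sum_{p\in P}\inv_p(\kappa\cup z'_p+\eta).
\end{equation}
By reciprocity, the right side is independent of $\eta$ and is linear in $(\kappa,(\xi_v))$.

\begin{lemma}\label{pairing}
The pairing \eqref{pair} is bilinear, and is independent of $P$ and of all choices. It vanishes if $c$ is a coboundary or $w'$ is trivial. Moreover:
\begin{enumerate}
\item if $c$ is Selmer, then $[c,w']=\CT(c,\zeta')$;
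\item $[c,(0,z')]=\sum_{p\mid\chi}e(n_p(c),z'_p)$;
\item if $y$ is a Selmer cocycle with $2y=\zeta'$ and $y(\tau_p)=z'_p$ for $p\mid\chi$, then $[c,w']=\CT(2c,y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Adding a $V$-valued cochain $t$ to $\tilde c$ adds $t\cup\zeta'$ to $\eta$. This leaves the terms at $\Sigma$ unchanged and adds $d(t\cup z'_p)$ at $p$. Changing $\tilde c_v$ changes $\xi_v$ by a Kummer class, which is orthogonal to $\zeta'$. If $p\nmid\chi$, all choices can be made unramified at $p$, so its term vanishes. For a coboundary $c$ we can take $\kappa=\xi_v=0$. For a trivial label take $\eta=\kappa\cup t$; then each local cocycle is a coboundary. Bilinearity is clear.

(1) The usual cochain formula \cite[\S12.2]{PS} has $\xi_p\cup\zeta'$ in place of $\kappa\cup z'_p$. The difference is $d(\xi_p\cup z'_p)$.

(2) Take $\eta=0$. Locally at $p$ we may assume that $c$ has values in $V$. The connecting maps of the self-dual sequence $0\to V\to N^\chi[4]\to V\to0$ are adjoint, so $\inv_p(\kappa\cup z'_p)=\langle c,\partial_pz'_p\rangle_p$. Now use \eqref{tate}.

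(3) Apply the usual formula for the Weil pairing $e_4$, with $4\tilde c=2c$. Since $e_4(u,y)=e(u,2y)$ for $u\in V$, we may use the same $\eta$, and we get the same terms at $\Sigma$. At $p\mid\chi$ we have $y=dz''$ with $2z''=z'_p$, and we argue as in (1).
\end{proof}

\subsection{Variation of the type}
The computation in the next lemma is a case of the variation formulae in \cite{S0,M2}.

\begin{lemma}\label{type}
There is a class function $\Theta$ on the preimage of $C$ in a finite quotient of $G_\Sigma$, with values in a finite $\F$-vector space, that has the following property. A finite subset of $\cP$ equals $\{p:p\mid\chi\}$ for some $\chi\in\cF$ if and only if $\sum_p\Theta(\sigma_p)$ lies in a fixed affine subspace. In that case $\chi$ is unique, and its type is an affine function of this sum.
\end{lemma}
\begin{proof}
As the $\Sigma$-class number is odd, class field theory shows that $\chi$ is unique. It exists exactly when $\sum_p\sigma_p$ has a prescribed image in the Galois group of the field generated by the square roots of the $\Sigma$-units. Lemma \ref{alt} deals with the parity.

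Let $\zeta,\zeta'$ represent elements of $S$. Then $\zeta\cup\zeta'$ is locally trivial, so it equals $dh$ for a cochain $h$ on $G_\Sigma$. Suppose $\chi,\chi+\psi\in\cF$, and apply \eqref{pair} to $c=\zeta$ for both twists, with the same $\tilde c$, $\tilde c_v$ and $P$. The two $\kappa$ differ by $\psi\cup\zeta$, so we may let the two $\eta$ differ by $\psi\cup h$. Hence $\CT(\zeta,\zeta')$ changes by
\[
\sum_{p\in P}\inv_p\big(\psi\cup(h+\zeta\cup z'_p)\big)=\sum_{p\mid\psi}(h+\zeta\cup z'_p)(\sigma_p).
\]
Let $g\in G_\Sigma$ act on $\F\times V$ by $(s,y)\mapsto(s+h(g)+e(\zeta(g),gy),\,gy+\zeta'(g))$. The summand at $p$ vanishes exactly when $\sigma_p$ has a fixed point, so it is a class function of $\sigma_p$.
\end{proof}

\section{Analytic preliminaries}\label{sec:analytic}
\subsection{Asymptotics for the family}
Let $\varphi$ be a class function on a fixed finite quotient of $G_\Sigma$, with $|\varphi|\le1$ and mean $\mu$. Apply the Selberg--Delange method \cite[Chapter II.5]{Te} to the associated product of powers of Artin $L$-functions. This gives, uniformly in $\varphi$,
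\begin{equation}\label{SD}
\sum_{\Nm\mathfrak d\le H}\ \prod_{p\mid\mathfrak d}\varphi(\sigma_p)=\big(c(\varphi)+O(1/\log H)\big)H(\log H)^{\mu-1}.
\end{equation}
Here $\mathfrak d$ runs over squarefree ideals prime to $\Sigma$. The constant $c(\varphi)$ is continuous in $\varphi$, and is positive for the characteristic function of $C$.

\begin{proposition}\label{count}
The types that occur in $\cF$ form an affine space. There is $c>0$ such that each of them is attained by $(c+o(1))H(\log H)^{\delta-1}$ characters with $\|\chi\|\le H$.
\end{proposition}
\begin{proof}
Apply \eqref{SD} to $\lambda\circ\Theta$, extended by zero outside $C$, for each character $\lambda$ of the span of the values of $\Theta$. We have $\mu<\delta$ unless $\lambda$ is trivial. So $\sum_p\Theta(\sigma_p)$ is equidistributed on this span, and Lemma \ref{type} applies.
\end{proof}

\subsection{Boxes}
We may now enlarge $\Sigma$. From here on, we assume that $F$ and $L$ have $\Sigma$-class number $1$, and that the decomposition groups above $\Sigma$ generate $\Gal(L/F)$. Fix a finite Galois extension $K/F$ containing $L$ and unramified outside $\Sigma$, through which $\Theta$ and all classes in $H^1(G_\Sigma,V)$ factor.

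Put $\ell=\log\log H$ and $\Delta=1+(\log H)^{-2}$. A prime is \emph{small} if its norm is at most $\exp(\ell^5)$. Divide the larger norms into intervals $(Q,\Delta Q]$. A \emph{box} is a product $X=X_1\times\dots\times X_r$ of disjoint subsets of $\cP$. Each $X_i$ is either a single small prime, of norm $Q_i$ say, or the set of all primes with norm in one interval $(Q_i,\Delta Q_i]$ and with a given Frobenius class in $\Gal(K/F)$. In the second case $\#X_i\ge Q_i(\log H)^{-4}$, by Chebotarev's theorem with the classical error term.

We choose decomposition groups so that the $\sigma_p$ with $p\in X_i$ have a common image $\sigma_i\in\Gal(K/F)$. By Lemma \ref{type}, if one point of $X$ comes from $\cF$, then every $x\in X$ defines a character $\chi_x\in\cF$, and all of these have the same type.

An index $i$ is \emph{split} if $\sigma_i=1$. It is \emph{low} if $\log Q_i\le\sqrt{\log H}$, and \emph{high} otherwise. Two indices are \emph{separated} if neither is small and the larger of the two numbers $\log Q_i$ is at least $\ell$ times the smaller.

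\begin{lemma}\label{boxes}
Apart from a proportion $o(1)$, the set $\{\chi\in\cF:\|\chi\|\le H\}$ is a disjoint union of boxes that satisfy the following, uniformly.
\begin{enumerate}
\item Each conjugacy class of $\Gal(K/F)$ above $C$, of density $\delta'$ say, occurs at $(\delta'/2+o(1))\ell$ low indices and at $(\delta'/2+o(1))\ell$ high indices.
\item There are $o(r)$ small indices. Every other index is separated from all but $o(r)$ indices.
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{count} we may work with all squarefree products $\mathfrak d$ of primes of $\cP$. Let $\mathcal Q\subset\cP$ and $1/2\le y\le2$. By \cite[Corollary 2.15]{MV}, the mean of $y^{\#\{p\in\mathcal Q:\,p\mid\mathfrak d\}}$ is
\[
\ll\exp\Big((y-1)\sum_{p\in\mathcal Q,\ \Nm p\le H}1/\Nm p\Big).
\]
Markov's inequality gives (1) and the first part of (2). With $y=2$ it also shows that almost every $\mathfrak d$ has at most $\sqrt\ell$ prime factors in each range $k\le\log\log\Nm p\le k+3\log\ell$ with $k\in\Z$. This gives the rest of (2).

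Finally, discard the $\mathfrak d$ with two prime factors in one interval, and those with $\Nm\mathfrak d>\Delta^{-2\ell}H$. Even among all ideals, these number $O(H\ell(\log H)^{-2})$.
\end{proof}

We call these boxes \emph{good}. From now on $X$ is a good box, $\E$ denotes a uniform average, and limits are uniform over good boxes as $H\to\infty$. Implied constants may depend on the fixed data and on the integers $m,n$ below. By (1) and the choice of $K$, we have $\cU^0_{\chi_x}=S$.

\begin{lemma}\label{cheb}
Let $M$ be a fixed finite $\F[\Gal(K/F)]$-module.
\begin{enumerate}
\item Let $\xi\in H^1(F,M)$ be unramified outside $\Sigma$ and the small $x_i$, and ramified at some small $x_i$. For each high split index $i$, the class $\xi$ is trivial at no more than $2/3$ of the primes of $X_i$.
\item There is $c>0$ such that the following holds with probability $1-O(2^{-cr})$. The classes in $H^1(F,M)$ that are trivial at $\Sigma$ and ramified only at high split $x_i$ surject onto $\bigoplus_{i\text{ small}}H^1_{\rm ur}(F_{x_i},M)$.
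\end{enumerate}
\end{lemma}
\begin{proof}
(1) Some coordinate of $\xi|_K$ is a non-trivial quadratic character of $K$, of conductor $\exp(O(\ell^6))$. Apply the prime number theorem for Hecke characters \cite[Theorem 5.13 and \S5.10]{IK} to the interval $(Q_i,\Delta Q_i]$. The error term is negligible, and an exceptional zero makes a negative contribution. So the character is trivial on a proportion at most $1/2+o(1)$ of the primes.

(2) By Poitou--Tate duality, failure requires a class as in (1), for the dual module, that is trivial at every high split $x_i$. There are $2^{o(r)}$ classes to consider and $\gg r$ such indices, so (1) gives the bound.
\end{proof}

\section{Cancellation in sums of pairings}\label{sec:cancel}
\subsection{Coordinates for cocycles}
Put $P=\bigcup X_i$. Consider the maximal pro-$2$ extension of $L$ unramified outside $\Sigma\cup P$. Let $\cG$ be its Galois group over $F$, and $\cG_0$ its Galois group over $L$. Choose $g_1,\dots,g_s\in G$, independently of $X$, by listing topological generators of one decomposition group in $G$ for each place of $L$ above $\Sigma$. We include the groups $G_v$ for $v\in\Sigma$. Note that $\chi_x(g_k)$ does not depend on $x$.

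The $g_k$ and the $\tau_p$ with $p\in P$ generate $\cG$. Indeed, the subgroup that they generate surjects onto $\Gal(L/F)$. Its intersection with $\cG_0$ fixes no quadratic extension of $L$, since such an extension would be unramified and split above $\Sigma$.

Let $E$ be the free profinite group on these generators, and let $E_0$ be the preimage of $\cG_0$. Lift each $\sigma_p$ to $E$, keeping the same name, and put $\rho_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-\Nm p}$.

\begin{lemma}\label{pres}
There is a set $\cR\subset\ker(E\to\cG)$ of size $O(1)$ with the following property. If a continuous homomorphism from $E$ maps $E_0$ to a pro-$2$ group, and kills $\cR$ and all $\rho_p$, then it factors through $\cG$.
\end{lemma}
\begin{proof}
Let $J$ be the maximal pro-$2$ quotient of $E_0$ modulo the normal closure in $E$ of the $\rho_p$. By inflation--restriction with coefficients in $\F$, the kernel of $J\to\cG_0$ is normally generated by
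\[
\dim H^1(J)-\dim H^1(\cG_0)+\dim\ker\big(H^2(\cG_0)\to H^2(J)\big)
\]
elements. Let $P_L$ be the set of primes of $L$ above $P$. By Schreier's lemma, $E_0$ is generated by $O(1)$ elements and conjugates of the $\tau_p$. Because of the $\rho_p$, these conjugates give at most $\#P_L$ elements of $J^{\rm ab}/2$. Kummer theory gives $\dim H^1(\cG_0)\ge\#P_L$, so the first difference is $O(1)$.

The maps to $\cG_0$ from the tame local groups at $P_L$ lift to $J$. So a class that dies in $H^2(J)$ is locally trivial at $P_L$. As $L$ has $\Sigma$-class number $1$, the group $H^2(\cG_0)$ injects into the Brauer group of $L$. Such a class is therefore determined by its invariants above $\Sigma$.
\end{proof}

For $n\ge2$ put $\cA_n=N[2^n]^s\times N[2^{n-1}]^r$. Given $\bc=(a_k;t_i)\in\cA_n$ and $x\in X$, let $c_x\colon E\to N^{\chi_x}$ be the cocycle with
\[
c_x(g_k)=a_k,\qquad c_x(\tau_{x_i})=t_i,\qquad c_x(\tau_p)=0\text{ for all other }p.
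\]
Write $\bc\in R_x$ if $c_x$ descends to an element of $R_{\chi_x}$.

We now use only labels with $z_p=z_i$ constant for $p\in X_i$. We say that $\bc$ \emph{has label} $(\zeta,z)$ if $2^{n-1}a_k=\zeta(g_k)$ and $2^{n-2}t_i=z_i$. Every $\bc\in R_x$ has a label: the cocycle $\zeta=2^{n-1}c_x$ equals $dz_i$ on $G_{x_i}$, so its class lies in $\cU^0_{\chi_x}=S$.

The \emph{signature} $\sig_n(x)$ is the homomorphism on $\cA_n$ that sends $\bc$ to the values of $c_x$ on $\cR$ and on $\rho_{x_1},\dots,\rho_{x_r}$. There are $2^{O(r^2)}$ signatures. By Lemma \ref{pres}, $\sig_n(x)$ determines which $\bc\in\cA_n$ lie in $R_x$.

If $\bc'=(a'_k;t'_i)\in\cA_{n+1}$ satisfies $2\bc'=\bc$, a direct computation gives $c'_x(\rho_{x_i})=(c_x+dt'_i)(\sigma_{x_i})$. So $\sig_{n+1}(x)$ also determines which $\bc\in\cA_n$ give Selmer cocycles.

\subsection{The cancellation theorem}
Fix $m\ge1$ and put $B=V^m$. On $B\times B$ define the quadratic form $q(z,z')=e(z,z')$, and write $\langle\,,\rangle_q$ for its polar form. Two $m$-tuples of labels $w=(\zeta,z)$ and $w'=(\zeta',z')$ define points $u_i=(z_i,z'_i)$, and an affine action of $G$ on $B\times B$.

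\begin{theorem}\label{cancel}
Let $n\ge2$, let $\bc\in\cA_n^m$ have label $w$, and let $w'$ be any $m$-tuple of labels. After renumbering, suppose that the indices $1,\dots,n$ are not small, and that $\log Q_n\ge\ell\log Q_i$ for $i<n$. Suppose also that either
\begin{enumerate}
\item $n=2$ and $q(g\cdot u_1-u_2)\ne0$ for some $g\in G$; or
\item $n\ge3$, $u_1=\dots=u_{n-2}$, and $\langle u_{n-1}-u_1,u_n-u_1\rangle_q\ne0$.
\end{enumerate}
Fix $x_i$ for $i>n$. Let $f_0,\dots,f_n$ be real functions bounded by $1$, where $f_0$ depends only on $\sig_n(x)$, and $f_i$ is independent of $x_i$ for $i\ge1$. Then
\[
\E_{x_1,\dots,x_n}\ f_0\cdots f_n\,1_{\bc\in R_x}(-1)^{[c_x,w']}\ll\exp(-\ell^4).
\]
\end{theorem}

The proof occupies the rest of the section. Adding a coboundary to $\bc$ and a trivial label to $w'$, we may assume $u_n=0$.

\subsection{Expansions}
Let $T$ be the $2$-adic Tate module of $A^m$, and identify $T/2T$ with $B$. Write $a_k=2^{-n}\hat a_k$ and $t_i=2^{1-n}\hat z_i$, with $\hat a_k,\hat z_i\in T$. Given subsets $P_i\subset X_i$ for $i\le n$, let $E$ act affinely on $T\otimes\Z[\eps_1,\dots,\eps_n]/(\eps_i^2+2\eps_i)$ by
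\[
g_k\cdot y=\chi_x(g_k)g_ky+\hat a_k,\qquad \tau_{x_i}\cdot y=2\hat z_i-y\ \ (i>n),\qquad\tau_p\cdot y=y+\eps_i(y-\hat z_i)\ \ (p\in P_i).
\]
The remaining $\tau_p$ act trivially.

For $I\subset[n]=\{1,\dots,n\}$ put $\eps_I=\prod_{i\in I}\eps_i$. For $\gamma\in E$, the coefficient of $\eps_I$ in $\gamma\cdot0$ depends only on the $P_i$ with $i\in I$, as one sees by setting the other $\eps_i$ to $0$. When $P_i=\{x_i\}$, call this coefficient $c_I(x_I;\gamma)$. Setting every $\eps_i$ to $-2$ shows that
\begin{equation}\label{expand}
\tilde c_x(\gamma)=2^{-n-1}\sum_{I}(-2)^{\#I}c_I(x_I;\gamma)\bmod T
\end{equation}
is a cocycle on $E$ with $2\tilde c_x=c_x$. The term $I=[n]$ does not contribute to $c_x$.

Modulo $2$ we obtain an affine action on $B\otimes\F[\eps_1,\dots,\eps_n]/(\eps_i^2)$ that depends on $\bc$ only through $w$. The same formulae define an action for $w'$. Call the two cocycles $\Phi$ and $\Phi'$. Since now $\eps_i^2=0$, expanding a word in the generators shows the following \emph{additivity}. For $y\in B$, the coefficient of $\eps_I$ in $\gamma\cdot y$ is the sum, over $x_I\in\prod_{i\in I}P_i$, of the corresponding coefficients for singletons.

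The \emph{colour} of $x$ is the following list of data, taken for $P_i=\{x_i\}$ and all $I\subsetneq[n]$:
\begin{itemize}
\item the values $c_I(x_I;\rho)$ modulo $2^n$, with $\bc$ replaced by each of $O(r)$ generators of $\cA_n^m$, where $\rho\in\cR$, or $\rho=\rho_{x_i}$ with $i\in I$ or $i>n$;
\item the coefficients of $\eps_I$ in $\Phi(\rho)$ and $\Phi'(\rho)$, for $\rho\in\cR$;
\item the coefficients of $\eps_I$ in $\sigma_{x_i}\cdot u_i$, for $i\in[n]\setminus I$ with $I\cup\{i\}\ne[n]$.
\end{itemize}
There are $2^{O(r^2)}$ colours, and each datum is independent of at least one of $x_1,\dots,x_n$. For $i\in[n]\setminus I$ we have $c_I(x_I;\rho_{x_i})=0$. So by \eqref{expand} the colour determines $\sig_n(x)$. Fix a colour class $Y$ on which $\bc\in R_x$.

\subsection{Sums over cubes}
Now let each $P_i$ have two elements. Then $E$ acts linearly through its action on $B$ times $\prod(1+\psi_i\eps_i)$. Here $\psi_i$ is the quadratic character that is trivial at $\Sigma$ and ramified exactly at $P_i$.

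Put $M=B\otimes\F[\eps_1,\dots,\eps_{n-1}]/(\eps_i^2)$. Extend $e$ linearly in the $\eps_i$ and take the coefficient of $\eps_{[n-1]}$. This defines an $E$-invariant pairing $(\,,)$ on $M$. Let $\Phi_0,\Phi_0'\colon E\to M$ be the reductions of $\Phi,\Phi'$ modulo $\eps_n$. Call $(P_1,\dots,P_{n-1})$ \emph{Galois} if both descend to $\cG$.

In that case $\Phi_0\cup\Phi'_0$ is locally trivial. At $v\in\Sigma$, both cocycles take values in $B$, and $(B,B)=0$. At $p\in P_i$, the cocycles $\Phi_0+dz_i$ and $\Phi'_0+dz'_i$ vanish on $\tau_p$. So they take values in $M^{\tau_p}=\eps_iM$, which is also isotropic.

As the $\Sigma$-class number is $1$, there is therefore a cochain $h$, unramified outside $\Sigma\cup P_1\cup\dots\cup P_{n-1}$, with
\begin{equation}\label{defh}
dh=\Phi_0\cup\Phi'_0,\qquad h(\tau_p)=(\eps_iz_i,z'_i)\quad\text{for }p\in P_i,\ i<n.
\end{equation}
To arrange the second condition, add characters ramified at just one prime outside $\Sigma$. Fix such an $h$ for each Galois tuple.

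Let $G'\subset G$ be the subgroup on which $\Phi_0\equiv\Phi'_0\equiv0\pmod{\eps_{n-1}}$. It has bounded index and does not depend on $P_{n-1}$. Since $\eps_{n-1}^2=0$, the restriction of $h$ to $G'$ is a homomorphism.

Let $p\in P_{n-1}$ and $g\in G$. Then $\gamma=g\tau_pg^{-1}$ lies in $G'$, and $\Phi_0(\gamma)=\eps_{n-1}(g\cdot z_{n-1})$. Expanding both sides of $h(\gamma g)=h(g\tau_p)$ by \eqref{defh} gives
\begin{equation}\label{ram}
h(g\tau_pg^{-1})=\big(\eps_{n-1}(g\cdot z_{n-1}),\ g\cdot z'_{n-1}\big).
\end{equation}
The right side is the coefficient of $\eps_{[n-2]}$ in $q(g\cdot u_{n-1})$.

\begin{lemma}\label{cube}
Suppose that $P_1\times\dots\times P_n\subset Y$. Then $(P_1,\dots,P_{n-1})$ is Galois, we have $G_p\subset G'$ for $p\in P_n$, and
\[
\sum_{x\in P_1\times\dots\times P_n}[c_x,w']=\sum_{p\in P_n}h(\sigma_p).
\]
\end{lemma}
\begin{proof}
By additivity, each coefficient listed in the last two parts of the colour becomes, for $I\ne\emptyset$, a sum of an even number of equal terms. So $\Phi$ and $\Phi'$ vanish on $\cR$ modulo $\eps_{[n]}$. For $p\in P_i$, the element $\rho_p$ acts as translation by $\eps_i(\sigma_p\cdot u_i-u_i)$, which also vanishes modulo $\eps_{[n]}$. The other $\rho_p$ act trivially. By Lemma \ref{pres}, $\Phi$ and $\Phi'$ descend to $\cG$ modulo $\eps_{[n]}$. The same argument with $i=n$ and $I\subset[n-2]$ gives $G_p\subset G'$ for $p\in P_n$.

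Choose a continuous section $\iota\colon\cG\to E$ with $\iota(1)=1$, and compute $[c_x,w']$ using $\tilde c=\tilde c_x\circ\iota$. We can use the same $\tilde c_v$ for all $x$. By \eqref{expand} and additivity, the alternating sum of the $\tilde c_x$ over the cube is the coefficient $\Phi_{[n]}$ of $\eps_{[n]}$ in $\Phi$. Hence the required sum is the right side of \eqref{pair} for
\[
\kappa(g,g')=\Phi_{[n]}\big(\iota(g)\iota(g')\iota(gg')^{-1}\big),\qquad\xi_v=\Phi_{[n]}\circ\iota.
\]

Write $\Phi\circ\iota=\Phi_0+\eps_n\Upsilon$. The cocycle relation for $\Phi$ gives $d\Upsilon=\psi_n\cup\Phi_0+\eps_{[n-1]}\kappa$. We may therefore take
\[
\eta=\Upsilon\cup\Phi'_0+\psi_n\cup h.
\]
For $v\in\Sigma$, the group $G_v$ is generated by some of the $g_k$. On it we thus have $\psi_n=0$ and $\Upsilon=\eps_{[n-1]}\xi_v$, so the term at $v$ vanishes.

For $p\in P$, put $\Psi=\Phi'_0+dz'_p$ and $\theta=h+\Phi_0\cup z'_p$ on $G_p$. The cocycle $\Psi$ is unramified and takes values in $\sum_i\eps_iM$. We have $d\theta=\Phi_0\cup\Psi$, and $\theta(\tau_p)=0$ by \eqref{defh}. So $\theta$ also factors through the unramified quotient. Adding $d(\Upsilon\cup z'_p)$ to $\kappa\cup z'_p+\eta$ gives the cocycle
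\[
\mu=\Upsilon\cup\Psi+\psi_n\cup\theta.
\]

The invariant of $\mu$ is the value of the tame relator in the central extension defined by $\mu$. As $\mu$ vanishes when its second argument lies in inertia, this value is $\mu(\tau_p^{\Nm p},\sigma_p)$. Since $z_n=0$, we have $\Upsilon(\tau_p^{\Nm p})\in\eps_{[n-1]}B$, which is orthogonal to the values of $\Psi$. So the invariant is $\psi_n(\tau_p)\theta(\sigma_p)$. This is $0$ for $p\notin P_n$. For $p\in P_n$ it is $h(\sigma_p)$, because $z'_n=0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{cancel}}
Let $J\subset[n]$. Let $f$ and $f_i$ be real functions bounded by $1$, with $f_i$ independent of $x_i$. Applying Cauchy--Schwarz once for each $i\in J$ gives
\begin{equation}\label{CS}
\Big|\E\,f\prod_{i\in J}f_i\Big|^{2^{\#J}}\le\E\prod_{\nu\in\{0,1\}^J}f(x^\nu).
\end{equation}
On the right, each $x_i$ with $i\in J$ is replaced by two independent copies $x_i^0,x_i^1$.

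Call a quantity \emph{negligible} if it is $O(\exp(-c\ell^5))$ for some $c>0$. The probability that two copies of a variable coincide is negligible. As there are $2^{O(r^2)}$ colours, it suffices to show that the right side of \eqref{CS} is negligible for $J=[n]$ and $f=1_Y(-1)^{[c_x,w']}$.

Fix $x^0$, write $x=x^1$, and put $P_i=\{x^0_i,x_i\}$. Define $\tilde f(x)=(-1)^{h(\sigma_{x_n})}$ if $(P_1,\dots,P_{n-1})$ is Galois and $G_{x_n}\subset G'$, and $\tilde f(x)=0$ otherwise. By Lemma \ref{cube}, away from coincidences, $\prod_\nu f(x^\nu)$ is $\tilde f(x)$ times a product of bounded functions, each independent of some $x_i$. Here we use that $1_Y$ is itself such a product.

Apply \eqref{CS} again, now with $J=[n-2]$. For $i\in J$, fix the two new copies $y_i^0,y_i^1$ of $x_i$, distinct from each other and from $x_i^0$. It remains to show that a bilinear sum
\begin{equation}\label{bil}
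\E_{p\in X_{n-1}}\E_{p'\in X_n}\ \beta(p)\beta'(p')(-1)^{\lambda_p(\sigma_{p'})},\qquad|\beta|,|\beta'|\le1,
\end{equation}
is negligible. Here $\beta$ is supported on the $p$ for which all $2^{n-2}$ tuples are Galois, and $\lambda_p$ is the sum of their cochains $h$. It is a character of the intersection $G''$ of their groups $G'$. The weight $\beta'$ is supported on the $p'$ with $G_{p'}\subset G''$.

We claim that $\lambda_p(g\tau_pg^{-1})=1$ for some $g$. For $n=2$ this is \eqref{ram} and the hypothesis. For $n\ge3$ take $g=\prod_{i\le n-2}\tau_{y_i^1}$. For a tuple that uses some $y_i^0$, the point $g\cdot u_{n-1}$ does not involve $\eps_i$, so \eqref{ram} is $0$. For the remaining tuple,
\[
g\cdot u_{n-1}=u_1+\prod_{i\le n-2}(1+\eps_i)\,(u_{n-1}-u_1).
\]
As $(1+\eps_i)^2=1$, \eqref{ram} equals $\langle u_1,u_{n-1}-u_1\rangle_q=1$. This proves the claim. The other characters $\lambda$ are unramified above $p$, so the $\lambda_p$ are pairwise distinct.

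View the $\lambda_p$ as quadratic Hecke characters of the fixed field $F''$ of $G''$. This field has bounded degree. Its discriminant and the conductors are $Q^{O(1/\ell)}$, where $Q=Q_n$. Each $p'$ in the support of $\beta'$ defines a prime of $F''$ of norm $\Nm p'$ with Frobenius $\sigma_{p'}$.

Apply Cauchy--Schwarz in $p'$, and extend the sum to all ideals $\mathfrak a$ of $F''$ with weight $e^{-\Nm\mathfrak a/Q}$. Each diagonal term is at most $Q(\log Q)^{O(1)}$. Each off-diagonal term is $Q^{1/2+O(1/\ell)}$, by Mellin inversion and the convexity bound. So the square of \eqref{bil} is
\[
\ll(\log H)^{O(1)}\big(1/\#X_{n-1}+Q^{-1/3}\big),
\]
which is negligible. \qed

\section{Moments of the Selmer group}\label{sec:moments}
\subsection{Setup}
Call a submodule $U$ \emph{balanced} if $t_\sigma(U)=0$ for all $\sigma\in C$. Each $V\otimes M$ is balanced. In the next two lemmas we assume only the following consequence of Condition \ref{cond}:
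\begin{equation}\label{weak}
\text{every submodule $U$ of every $V^m$ is balanced or has $t(U)<0$.}
\end{equation}

Fix $m$, and put $B=V^m$ and $\Pi=\prod_i\#B^{\sigma_i}$. A \emph{candidate} is an element $\bc=(a;z)\in\cA_2^m$ that has a label $(\zeta,z)$. Call it \emph{Selmer} if $c_x$ is a Selmer cocycle. By Lemma \ref{pairing},
\begin{equation}\label{kane}
1_{\bc\text{ Selmer}}\,(-1)^{\CT(c_x,\zeta')}=\Pi^{-1}1_{\bc\in R_x}\sum_{z'}(-1)^{[c_x,(\zeta',z')]},
\end{equation}
where the sum runs over all $z'$ for which $(\zeta',z')$ is a label.

Two separated indices $i,i'$ are \emph{linked} if $q(g\cdot u_i-u_{i'})\ne0$ for some $g\in G$. This relation is symmetric. There are $2^{O(r)}$ pairs $(\bc,z')$. So, by Theorem \ref{cancel}, we may discard all those with linked indices when averaging over $X$.

Suppose that $\zeta$ takes values in a submodule $U\subset B$. The reduction $\bar c$ of $c_x$ modulo $U$ is a cocycle on $E$ with values in $(A^m/U)[2]$, a module unaffected by twisting. It depends only on $a$ and on the pairs $(x_i,z_i)$ with $z_i\notin U$.

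Call a value $z_i\in U$ \emph{admissible} if it is the image of a fixed point of $\sigma_{x_i}$, for the affine action of $\bar c$, under the doubling map $(A^m/U)[2]\to U$. This map has kernel $B/U$, which is dual to $U^\perp$. So the number of admissible values is $0$ or
\begin{equation}\label{adm}
2^{t_{\sigma_i}(U)}\,\#B^{\sigma_i}/\#(U^\perp)^{\sigma_i}.
\end{equation}
For split $i$, this number is $\#U$. If $\bc\in R_x$, admissibility says that $n_{x_i}(c_x)$ lies in the image of $U$, that is, it is orthogonal to $(U^\perp)^{\sigma_i}$.

Fix $\epsilon>0$, sufficiently small in terms of $m$. A candidate is \emph{$U$-generic} if $\zeta$ and all $z_i$ take values in $U$, and each element of $U$ occurs as $z_i$ at $\epsilon r$ or more low split indices, and at $\epsilon r$ or more high split indices.

\subsection{The error term}
\begin{lemma}\label{generic}
Consider the Selmer candidates that cannot be made $U$-generic, for a balanced $U$, by adding a coboundary. Their expected number is $o(1)$.
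\end{lemma}
\begin{proof}
Call a value \emph{popular} if it occurs as $z_i$ at $\epsilon r$ or more indices. Take the affine span of the $G$-orbits of the popular values. After adding a coboundary, it is a submodule $U$, and $\zeta$ takes values in $U$. Call $i$ \emph{exceptional} if $z_i\notin U$. There are $O(\epsilon r)$ exceptional indices.

Below, $\epsilon'$ denotes quantities that tend to $0$ with $\epsilon$. Fix $U$, $a$, the exceptional indices and their values, and a set $I$ consisting of one non-small index for each popular value. There are $2^{\epsilon'r}$ choices. Let $J$ be the set of non-exceptional indices separated from all of $I$.

The indicator that $\bc$ is Selmer is at most the product of two factors. The first is the indicator that all non-exceptional $z_i$ are admissible. The second is the average of $1_{\bc\in R_x}(-1)^{[c_x,(0,z')]}$ over the $z'$ supported on $J$.

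Suppose $z'_i\notin U^\perp$ for some $i\in J$. Then the affine function $y\mapsto e(y-z_i,z'_i)$ is non-zero on $U$, so $i$ is linked to an index in $I$. With the other primes fixed, the first factor is a product of functions of one variable. So Theorem \ref{cancel} removes these terms. The remaining $z'$ form a proportion $\prod_{i\in J}\#(U^\perp)^{\sigma_i}/\#B^{\sigma_i}$. Summing over the $z_i$, and using \eqref{adm} and Lemma \ref{boxes}, we obtain the bound $2^{(t(U)+\epsilon')r}$.

This suffices if $t(U)<0$. For balanced $U$ we save a further factor $2^{-cr}$, with $c>0$ independent of $\epsilon$, in each of three cases.

\emph{Some exceptional index $i_0$ is not small.} Add $i_0$ to $I$, and omit the admissibility conditions at split indices. This does not affect the bound. For split $i\in J$, the first factor is now independent of $x_i$. So Theorem \ref{cancel} for the pair $i_0,i$ also removes the terms with $z'_i\in U^\perp$ and $e(z_{i_0},z'_i)\ne0$. This saves a factor $2$ for each such $i$.

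\emph{There are exceptional indices, and all are small.} Then $\bar c$ is independent of $x$, and we may assume that it descends to $G$. Admissibility at a high split index forces $\bar c$ to be trivial there. Apply Lemma \ref{cheb}(1).

\emph{No index is exceptional.} The values at split indices range over all of $U$. By Chernoff's bound, the choices that are not $U$-generic form a proportion at most $2^{-cr}$.
\end{proof}

\subsection{The main term}
Fix a balanced $U$, cocycles $\zeta,\zeta'$ representing elements of $S^m$ with $\zeta$ valued in $U$, and $a$ with $2a_k=\zeta(g_k)$. Let $W$ run over the $G$-stable affine subspaces of $B\times B$ whose first projection is $U$, and whose direction $W_0$ is maximal isotropic for $q$. Note that $W_0\cap(0\times B)=0\times U^\perp$. Put
\[
\Omega_x(a,W)=\Pi^{-1}\sum_{z,z'}(-1)^{[c_x,(\zeta',z')]}.
\]
The sum is over $\bc=(a;z)\in R_x$ with all $z_i\in U$, and over labels $(\zeta',z')$ with $u_i\in W$ for all non-small $i$.

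\begin{lemma}\label{gauss}
\begin{enumerate}
\item Summing over the $U$-generic Selmer candidates with the given $a$, we have
\[
\E\sum_{\bc}(-1)^{\CT(c_x,\zeta')}=\sum_W\E\,\Omega_x(a,W)+o(1).
\]
\item We have $\E\,|\Omega_x(a,W)|=O(1)$.
\item If $t(W_0)<0$, then $\Omega_x(a,W)=o(1)$.
\item If $W_0$ is balanced and $a=0$, then $\Omega_x(a,W)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a term of \eqref{kane} in which $\bc$ is $U$-generic and no indices are linked. For each element of $U$, choose a point above it that equals $u_i$ for $\gg r$ indices. By Lemma \ref{boxes}(2), $q$ vanishes on the differences of points in the $G$-orbits of the chosen points. It also vanishes on their differences with every non-small $u_i$.

So the affine span of these orbits, enlarged by $0\times U^\perp$, is one of the spaces $W$. By maximality it contains every non-small $u_i$, and it is the only $W$ that does. Conversely, points of $W$ are never linked. This proves (1), except that $\Omega_x$ is restricted to $U$-generic candidates.

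Let $Z$ be the group of labels $(0,z')$ with $z'_i\in U^\perp$ for all non-small $i$. Let $Z_0\subset Z$ be the subgroup where this holds for all $i$, so that $[Z:Z_0]=2^{o(r)}$. For a given $\bc$, the permitted $z'$ form a coset of $Z$, or there are none. Hence
\begin{equation}\label{signs}
\Omega_x(a,W)=\frac{\#Z}\Pi\sum_{\bc}\pm1,
\end{equation}
where $\bc$ runs over the candidates that are orthogonal to $Z$ and have a permitted $z'$. For these, all $z_i$ are admissible. By \eqref{adm} there are at most $\Pi/\#Z_0$ admissible $z$. The non-generic ones form an exponentially small proportion, so they contribute $o(1)$.

(2) The admissible $\bc\in R_x$ with the given $a$, if there are any, form a coset of the group of those with $a=0$. This group contains a subgroup of bounded index of the $U$-valued cocycles in Lemma \ref{cheb}(2). When the conclusion of that lemma holds, the annihilator in $Z$ of those cocycles is $Z_0$. Only a proportion $O(1/[Z:Z_0])$ of the coset is then orthogonal to $Z$, and \eqref{signs} is $O(1)$. Otherwise it is at most $2^{o(r)}$, and this case has probability $O(2^{-cr})$.

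(3) Let $p=x_i$. For $u,u'\in W_0^{\sigma_i}$, put $\omega_p(u,u')=\langle\partial_pu,\hat u'\rangle_p$. Here $\hat u'\in H^1(F_p,W_0)$ is any class with $\hat u'(\tau_p)=u'$, and the Tate pairing is taken for $\langle\,,\rangle_q$. Since $W_0$ is isotropic, $\omega_p$ is well defined, and $\omega_p(u,u')+\omega_p(u',u)=\langle\hat u,\hat u'\rangle_p=0$.

The radical of $\omega_p$ is the kernel of $\partial_p\colon W_0^{\sigma_i}\to H^1(F_p,B^2/W_0)$. This is the connecting map of
\[
0\to B^2/W_0\to(A^{2m}/W_0)[2]\to W_0\to0.
\]
As $B^2/W_0$ is dual to $W_0$, we get
\begin{equation}\label{rad}
\dim W_0^{\sigma_i}+\dim\rad\omega_p=2\dim B^{\sigma_i}+t_{\sigma_i}(W_0).
\end{equation}

The exponent in $\Omega_x$ is a quadratic function of $(z,z')$. We compute its polar form on two differences $(z,z')$ and $(y,y')$ whose coordinates all lie in $W_0$. They give $U$-valued cocycles $c$ and $f$ that vanish on $G_v$ for $v\in\Sigma$.

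At each $p=x_i$, lift $f$ to $(f,f'_p)\in H^1(F_p,W_0)$ with value $(y_i,y'_i)$ at $\tau_p$. Modulo $U^\perp$, the $f'_p$ are the localisations of one global class, namely the image of $f$ under the map $U\to B/U^\perp$ defined by $W_0$. Reciprocity gives $\sum_p\langle c,f'_p\rangle_p=0$. Also $\langle c,f'_p\rangle_p=\langle c,\partial_py'_i\rangle_p+\langle\partial_pz_i,f'_p\rangle_p$. So the polar form is
\[
\sum_p\big(\langle c,\partial_py'_i\rangle_p+\langle f,\partial_pz'_i\rangle_p\big)=\sum_p\omega_p\big((z_i,z'_i),(y_i,y'_i)\big).
\]

Fix the $u_i$ at small indices, in one of $2^{o(r)}$ ways. By Lemma \ref{pres}, the condition $\bc\in R_x$ imposes $O(1)$ affine conditions on $z$. The usual bound for quadratic Gauss sums and \eqref{rad} now give $|\Omega_x(a,W)|\le2^{t(W_0)r/2+o(r)}$.

(4) Put $I=0\times(U^\perp)^{\sigma_i}$. Its orthogonal complement $I^\perp$ for $\omega_p$ consists of the points of $W_0^{\sigma_i}$ with admissible first coordinate. So $\dim I^\perp\le\dim B^{\sigma_i}$ by \eqref{adm}, and $I^{\perp\perp}=I+\rad\omega_p\subset I^\perp$. By \eqref{rad}, $\dim I^\perp+\dim I^{\perp\perp}=2\dim B^{\sigma_i}$.

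It follows that $I^\perp$ is totally isotropic, and that it projects onto the admissible values. The sum \eqref{signs} is therefore either empty or taken over the whole group of candidates orthogonal to $Z$. On this group the exponent has zero polar form and vanishes at $0$. So the sign is a character, and the sum is non-negative.
\end{proof}

Put $D=\{y\in\Sel:2y\in S\}/S$. Doubling maps $D$ onto $S\cap V_2$, with kernel $V_1/S$. The pairing $\CT$ is defined on $D\times S^0$.

\begin{proposition}\label{moments}
Assume Condition \ref{cond}. For $\zeta,\zeta'\in(S^0)^m$ put
\[
\mathcal M(\zeta,\zeta')=\E\sum_y(-1)^{\CT(y,\zeta')},
\]
where $y$ runs over the linearly independent tuples in $D^m$ with $2y=\zeta$. Then $\mathcal M(0,0)\to2^{m(m+1)/2}$. Moreover $\mathcal M(\zeta,\zeta')\to0$, unless $\zeta'=\phi\zeta$ for a symmetric $m\times m$ matrix $\phi$ over $\F$.
\end{proposition}
\begin{proof}
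Fix cocycles representing $\zeta$ and $\zeta'$. Each $y\in D^m$ with $2y=\zeta$ comes from exactly $\#S^m\#B$ Selmer candidates. Now $y$ is dependent exactly when some non-zero linear combination of the coordinates has constant values $z_i$. So a $B$-generic candidate gives an independent tuple, while a $(V\otimes M)$-generic one with $M\ne\F^m$ does not. By Lemmas \ref{generic} and \ref{gauss}(1), with $U=B$,
\[
\#S^m\#B\cdot\mathcal M(\zeta,\zeta')=\sum_W\E\sum_a\Omega_x(a,W)+o(1).
\]

Each $W$ is the graph of an affine map $z\mapsto\phi z+t$. By Lemma \ref{gauss}(3) and Condition \ref{cond}, we may assume that $\phi$ is an $m\times m$ matrix over $\F$. Isotropy then says that $\phi$ is symmetric, and $G$-stability says that $\zeta'=\phi\zeta+dt$. This proves the second claim.

Let $\zeta=\zeta'=0$. There are $2^{m(m+1)/2}\#B^G$ pairs $(\phi,t)$. For each, $[c_x,(0,\phi z+t)]=0$ by Lemmas \ref{alt} and \ref{pairing}. Hence $\Pi\sum_a\Omega_x(a,W)$ is a product of two numbers. The first is the number of cocycles representing $\cU_{\chi_x}^m$, which is $\Pi\,\#S^m\#B/\#B^G$ by \eqref{dimU}. The second is the number of labels $(0,z')$ that are supported on small indices and are orthogonal to all these cocycles. It is always at most $2^{o(r)}$, and by Lemma \ref{cheb}(2) it is $1$ with probability $1-O(2^{-cr})$. The first claim follows.
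\end{proof}

The function $\alpha$ has mass $1$ on each parity class, and $\alpha(j)\prod_{i<m}(2^j-2^i)=2^{m(m+1)/2}\alpha(j-m)$ for $j\ge m$. So $2^{m(m+1)/2}$ is also the expected number of independent $m$-tuples in $\F^j$ in the model. In particular $\sum_j\alpha(j)2^{mj}=2^{m^2/2+O(m)}$.

\subsection{Proof of Theorem \ref{main}(2)}
Suppose that $j$ has the law of the model for every type. On each family obtained by enlarging $\Sigma$, the variable $j$ is then tight, and its limiting laws are $O(\alpha)$.

For a submodule $U\subset V^m$ put $t_\chi=\sum_{p\mid\chi}t_{\sigma_p}(U)$. By \cite[Proposition 2.5]{S2} we have $\#\Sel_2(A^\chi)^m\gg2^{t_\chi}$. Suppose that $U$ is not balanced. Apply \eqref{SD} to $\exp(\sqrt{-1}\,y\,t_\sigma(U)/\sqrt\ell)$ for real $y$, multiplied by the characters that detect membership of $\cF$. We find that $(t_\chi-\delta t(U)\ell)/\sqrt\ell$ tends to a centred Gaussian of positive variance. Tightness forces $t(U)<0$. Thus \eqref{weak} holds.

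By Lemmas \ref{generic} and \ref{gauss}(1),(2), each moment $\E\,2^{mj}$ is now bounded on good boxes. By uniform integrability, the mean of $2^{mj}$ over the union of the good boxes has upper limit at most $2^{m^2/2+O(m)}$. In the rest of this proof, the constants in $O(m)$ do not depend on $m$.

Suppose that Condition \ref{cond} fails. Take a balanced $U_0\subset V^{m_0}$ that is not of the form $V\otimes M$, with $m_0$ minimal. Then $U_0$ contains no non-zero $V\otimes M$, and lies in no proper $V\otimes M$. Put $d=km_0$ and $m=3d$. For each linear map $f\colon\F^{2d}\to\F^d$, set
\[
U_f=\{(u+fv,v):u\in U_0^k,\ v\in V^{2d}\}\subset V^m.
\]
These $2^{2d^2}$ submodules are balanced. They are distinct, by the first property of $U_0$.

Apply Lemma \ref{gauss} with $U=U_f$, $a=0$ and $\zeta'=0$. By parts (3) and (4), every $W$ contributes at least $-o(1)$. Each symmetric matrix $\phi$ gives a space $W=\{(u,\phi u+u'):u\in U,\ u'\in U^\perp\}$. For this $W$, all signs in \eqref{signs} are $+1$ by Lemma \ref{alt}. There are $\Pi/\#Z_0$ admissible $z$, and $\cR$ imposes $O(m)$ linear conditions on them. Orthogonality to $Z$ costs a factor at most $[Z:Z_0]$. So $\Omega_x(0,W)\ge2^{-O(m)}$.

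The space $W$ determines the form $e(u,\phi u')$ on $U$. To count these forms we may change basis so that $f=0$. The form then determines the symmetric $2d\times2d$ block of $\phi$. By the second property of $U_0$, it also determines the off-diagonal block. So we obtain at least $2^{4d^2}$ spaces $W$.

No candidate is generic for two different submodules, and there are $2^{mj+O(m)}$ Selmer cocycles with values in $B$. Hence $\E\,2^{mj}\ge2^{6d^2-O(m)}=2^{2m^2/3-O(m)}$ on every good box, once $H$ is large. For large $m$ this is a contradiction. \qed

\section{Higher descents}\label{sec:higher}
Throughout this section we assume Condition \ref{cond}.

\subsection{Decomposing the pairings}
On $V_k$ put $\langle2^{k-1}y,v\rangle_k=\CT(y,v)$. This is a symmetric form with radical $V_{k+1}$. It is alternating for $k\ge2$, because $2\mathfrak c=0$. Put $S_k=S\cap V_k$, let $S_k^\perp$ be its orthogonal complement in $V_k$, and put $S_k^0=S_k\cap S_k^\perp$ and $Y_k=S_k^\perp/S_k^0$. The form has three pieces:
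\begin{itemize}
\item[$(a_k)$] the form on $S_k$, with radical $S_k^0$;
\item[$(b_k)$] the pairing on $S_k^0\times V_k/S_k$, with left kernel $S_{k+1}$ and right kernel $Y_k$;
\item[$(c_k)$] the alternating form on $Y_k$, with radical $V_{k+1}/S_{k+1}$.
\end{itemize}
Put $O_n=(S_n,S_n^0,\dim Y_{n-1})$ for $n\ge2$. Since $\dim V_k/S_k=\dim Y_k+\dim S_k^0-\dim S_{k+1}$, the type and $O_2,\dots,O_n$ determine $(\dim V_k,S_k)$ for $k<n$.

In the model, writing each form in blocks shows that $(b_1),(c_1),(a_2),(b_2),\dots$ are successively uniform. Moreover, $(c_k)$ and $(a_{k+1})$ are independent given the earlier pieces. We may therefore reveal the pieces in the order
\[
(b_1),(a_2);\quad(c_1),(b_2),(a_3);\quad(c_2),(b_3),(a_4);\quad\dots
\]

Each group of three can be read off a single form. Let $\pi\colon D'\to S'$ be a surjection of vector spaces with kernel $Y$. An alternating form on $D'$ induces:
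\begin{itemize}
\item[$(c)$] a form on $Y$, with radical $Y'$ say;
\item[$(b)$] a pairing on $S'\times Y'$;
\item[$(a)$] a form on $\pi(Y^\perp)$, which is the left kernel of $(b)$.
\end{itemize}
If the form on $D'$ is uniform, then these are successively uniform, as one sees by splitting $\pi$. The radical of $D'$ is an extension of the radical of $(a)$ by the right kernel of $(b)$.

For $n\ge3$, let $D_n\subset D$ be the image of $\{2^{n-3}y:y\in S^\perp,\ 2^{n-2}y\in S\}$. The rule $(2^{n-3}y,y')\mapsto\CT(y,y')$ defines a form on $D_n$. It is alternating, because $\CT$ is alternating on $S^\perp$.

\begin{lemma}\label{three}
Doubling gives a surjection $\pi\colon D_n\to S^0_{n-1}$ with kernel $Y_{n-2}$. The pieces $(c),(b),(a)$ of the form on $D_n$ are $(c_{n-2}),(b_{n-1}),(a_n)$.
\end{lemma}
\begin{proof}
An element $v\in V_k$ equals $2^{k-1}y$ with $y\in S^\perp$ if and only if $v\in S_k^\perp$. Indeed, $y$ may be changed by any element of $\Sel[2^{k-1}]$, and the annihilator of this group in $S$ is $S_k$. Taking $k=n-1$ and $k=n-2$ gives the image and the kernel of $\pi$.

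The claims about $(c)$ and $(b)$ follow from the definitions. For $(a)$, write two elements of $S_n$ as $\zeta=2^{n-1}y$ and $\zeta'=2^{n-1}y'$. Then $2^{n-2}y$ and $2^{n-2}y'$ are lifts to $D_n$ that are orthogonal to $\ker\pi$. They pair to $\CT(2y,2^{n-2}y')=\langle\zeta,\zeta'\rangle_n$.
\end{proof}

\begin{lemma}\label{lift}
For $n\ge3$, the map $\bc\mapsto2^{n-2}c_x$ sends $\{\bc\in\cA_n:\bc\in R_x\}$ onto $D_n$. Its kernel consists of the $\bc$ with trivial label. If $\bc'$ has label $w'$, then the images of $\bc$ and $\bc'$ pair to $[c_x,w']$.
\end{lemma}
\begin{proof}
If $c\in R_{\chi_x}$, then $2c$ is Selmer, and it lies in $S^\perp$ by Lemma \ref{pairing}(1).

Conversely, let $y\in S^\perp$, and form $\tilde y,\kappa,\xi_v$ as in \eqref{pair} with $P=\{x_1,\dots,x_r\}$. The class of $\kappa$ is locally trivial. Every locally trivial class in $H^1(G_{\Sigma\cup P},V)$ lies in $S$, and its Poitou--Tate pairing with $\kappa$ is its Cassels--Tate pairing with $y$. So $\kappa$ is a coboundary, and we may take $\tilde y$ to be a cocycle.

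Now $\sum_{v\in\Sigma}\langle\xi_v,\zeta'\rangle_v=\CT(y,\zeta')=0$ for all $\zeta'\in S=\cU^0_{\chi_x}$. By Poitou--Tate duality, some class in $H^1(G_{\Sigma\cup P},V)$ agrees with every $\xi_v$ modulo the Kummer image. Subtracting it from $\tilde y$ gives $c\in R_{\chi_x}$ with $2c=y$. If $2^{n-2}y\in S$, add a coboundary to $c$ so that $2^{n-1}c$ is a $V$-valued cocycle representing this element of $S$. The coordinates of $c$ then lie in $\cA_n$. This proves surjectivity.

A $V$-valued Selmer class that is unramified at every $x_i$ lies in $S$, and this gives the kernel. The last claim is Lemma \ref{pairing}(3).
\end{proof}

\subsection{The first step}
\begin{proposition}\label{base}
On good boxes, the law of $(j,O_2)$ tends to its law in the model.
\end{proposition}
\begin{proof}
We use the following variant of an argument of Heath-Brown \cite{HB}. Let $\nu$ be a signed measure on the non-negative integers of one parity. Suppose that $\sum_j|\nu(j)|2^{kj}\le2^{k^2/2+O(k+1)}$ and $\sum_j\nu(j)2^{kj}=0$ for all $k\ge0$. Then $\nu=0$.

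To see this, fix $j_0$ of that parity, and let $f(t)=\prod(1-2^{-j}t)$, the product being over the other $j$ of that parity. The $k$-th Taylor coefficient of $f$ has size at most $2^{-k^2+O(k)}$. So we may sum term by term, and $\nu(j_0)f(2^{j_0})=\sum_j\nu(j)f(2^j)=0$.

By Proposition \ref{moments}, the moments of $2^j$ tend to those of the model. They are therefore uniformly integrable. Applying the above to subsequential limits shows that the law of $j$ tends to $\alpha$.

Fix $j_0\ge0$, and independent elements $\zeta_1,\dots,\zeta_d\in S^0$ with $d\ge0$. Fix also $\zeta'_1,\dots,\zeta'_{j_0}\in S^0$, and coefficients $\lambda_{ik}\in\F$ for $i<k\le d$. Put
\[
\Xi(x)=\sum_{v,y}(-1)^{\sum_i\CT(v_i,\zeta'_i)+\sum_{i<k}\lambda_{ik}\CT(y_i,\zeta_k)}.
\]
Here $v$ runs over the independent $j_0$-tuples in $V_1/S$, and $y_i$ runs over the lifts of $\zeta_i$ to $D$. Assume either that $d=0$ and some $\zeta'_i\ne0$, or that some $\lambda_{ik}\ne0$. Then $\E\,\Xi$ is one of the moments in Proposition \ref{moments} for which no symmetric $\phi$ exists.

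The same holds after appending $k$ further independent elements of $V_1/S$, paired with $0$. This multiplies $\Xi$ by a polynomial of degree $k$ in $2^j$. So $\E\,\Xi\,2^{kj}\to0$ for all $k$. Since $|\Xi|\le2^{(j_0+d)j}$, the argument above gives $\E\,\Xi\,1_{j=j_0}\to0$.

When $j=j_0$, the tuple $v$ runs over the bases of $V_1/S$. The sum over $y$ is empty unless all $\zeta_i\in S_2$, and then it has $2^{j_0d}$ equal terms. By Fourier inversion, the case $d=0$ shows that $(b_1)$ is asymptotically uniform in a random basis. The other case shows that $(a_2)$ is asymptotically uniform, conditionally on any value of $(b_1)$ with left kernel $\langle\zeta_1,\dots,\zeta_d\rangle$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}
Let $n\ge3$. By Lemma \ref{lift}, $\sig_n(x)$ determines $D_n$ as a space of labels modulo trivial labels, together with the map $\pi$. By Lemma \ref{three} it therefore determines $S^0_{n-1}$ and $\dim Y_{n-2}$. It also determines $S_{n-1}$, which consists of the classes $2^{n-2}c_x$ with $\bc\in\cA_{n-1}$ Selmer. As it determines the lower signatures too, it determines $O_2,\dots,O_{n-1}$.

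We claim that the form on $D_n$ is asymptotically uniform, conditionally on $\sig_n(x)$. Since $\dim D_n\le j+\dim S$ is tight, we may fix $m=\dim D_n$. For each signature, choose $\bc_1,\dots,\bc_m\in R_x$ whose labels $w_1,\dots,w_m$ form a basis of $D_n$. The candidate $2^{n-2}(\bc_1,\dots,\bc_m)$ is Selmer and is independent in $D$. By Lemma \ref{generic} it is $B$-generic, except for signatures of total probability $o(1)$.

A non-trivial character of the space of alternating forms, evaluated at our form, is
\[
(-1)^{\sum_{i<k}\lambda_{ik}[c_{i,x},w_k]},
\]
where $\lambda$ is a non-zero strictly upper triangular matrix. This is the sign in Theorem \ref{cancel} with $w'=\lambda w$, so that $u_i=(z_i,\lambda z_i)$. As $\lambda+\lambda^{\mathsf T}\ne0$, there are $z,\tilde z\in B$ with $e(z,\lambda\tilde z)+e(\tilde z,\lambda z)=1$.

By genericity and Lemma \ref{boxes}(2), we can choose $n-2$ low indices with value $0$ and one with value $z$, none of them small. We can then choose a high index with value $\tilde z$ that is separated from all of these. Theorem \ref{cancel}, with $f_0$ the indicator of the signature, bounds the sum by $O(\exp(-\ell^4))$. Summing over the $2^{O(r^2)}$ signatures proves the claim.

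By the claim and Lemma \ref{three}, the law of $O_n$ given $O_2,\dots,O_{n-1}$ tends to its law in the model. With Proposition \ref{base}, induction gives convergence of every finite part of the sequence $(\dim V_k,S_k)$ on good boxes. Lemma \ref{boxes} and Proposition \ref{count} transfer this to each type.

If $k\ge2$ and $\dim V_k\le1$, then $V_{k'}=V_k$ for all $k'\ge k$, because the forms are alternating. In the model, the probability that $\dim V_k\le1$ tends to $1$ as $k\to\infty$. So the whole sequence converges in total variation. \qed

\section{Hasse principle for $2$-coverings}
A locally soluble torsor under an abelian variety is unobstructed if and only if its class in the Shafarevich--Tate group is divisible. This follows from Manin's description of the Cassels--Tate pairing and \cite[Theorem 2 and Proposition 18]{Cr}. So for $\zeta\in S$, the torsor $Y_\zeta^\chi$ is unobstructed exactly when $\zeta\in\bigcap_kS_k$.

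\begin{proof}[Proof of Theorem \ref{hasse}]
By Theorem \ref{main} we may compute in the model. The corank of a uniform alternating form on $\F^R$ has limiting law $\alpha$ as $R\to\infty$ with $R\equiv j\pmod2$; see \cite[Case 2.13]{S2}.

Put $D'_2=\F^R\oplus S^0$, with projection $\pi$ to $S^0$. For $n\ge2$, let $D'_{n+1}$ be the radical of a uniform alternating form on $D'_n$. Decompose each form into the pieces $(c),(b),(a)$ of Section \ref{sec:higher}. As $R\to\infty$ these reproduce the model, with the radical of the first piece in the role of $V_1/S$, and with $\pi(D'_n)=S^0_{n-1}$. Hence $\bigcap_kS_k$ has the limiting law of $\pi(\bigcap_nD'_n)$.

If $j+\dim S^0$ is even, then $\bigcap_nD'_n=0$ almost surely. If it is odd, the intersection is almost surely a line, and by symmetry this line is uniformly distributed in $D'_2$. A given non-zero $\zeta\in S^0$ lies in its image with probability $2^R/(2^R\#S^0-1)$. This tends to $1/\#S^0$.
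\end{proof}

\begin{proof}[Proof of Corollary \ref{kummer}]
At $p\mid\chi$, the unramified class $\zeta$ lies in the Kummer image only if it is trivial. So the $\chi$ for which $Y^\chi_\zeta$ is everywhere locally soluble form the union of the finitely many families $\cF$ with $\zeta\in S$. Apply Proposition \ref{count} and Theorem \ref{hasse} to each type in each family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{quartic}]
For an elliptic curve $\CT$ is alternating, so $S^0=S$ has order $2$. Theorem \ref{hasse} gives the first claim. By Theorem \ref{main}, $100\%$ of the twists have corank $1$, and this gives the second.
\end{proof}

\end{document}
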